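# The Manin–Peyre conjecture for spherical varieties of split reductive groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Manin's conjecture, with Peyre's constant and with equidistribution, for every smooth projective spherical variety of a split reductive group over any number field. There is no restriction on the dimension, the rank or the generic stabilizer, and the exceptional thin set is explicit.

## 1. Introduction

A normal variety with an action of a connected reductive group $G$ is *spherical* if a Borel subgroup has a dense orbit. Derenthal and Gagliardi [DG] began a programme to prove Manin's conjecture [FMT, BM, P1, P2] for these varieties. We settle the smooth case for all split groups.

**Theorem A.** *Let $F$ be a number field with adele ring $\mathbb A$, let $G$ be a split connected reductive group over $F$, and let $X$ be a smooth projective spherical $G$-variety over $F$ of positive dimension. Let $\mathsf H$ be the height attached to any adelic metric on $-K_X$, let $\tau$ be the associated Tamagawa measure on $X(\mathbb A)$, and let $\rho=\operatorname{rk}\operatorname{Pic}X$. There is a thin set $Z\subset X(F)$ such that, for every continuous function $f$ on $X(\mathbb A)$,*
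$$\sum_{x\in X(F)\setminus Z,\ \mathsf H(x)\le R}f(x)=\Big(\alpha(X)\int f\,d\tau+o(1)\Big)R(\log R)^{\rho-1}\qquad(R\to\infty).$$

Here $\alpha(X)$ is Peyre's effective cone constant. Since $X$ is rational, $\alpha(X)\tau(X(\mathbb A))$ is exactly the constant predicted by Peyre.

The set $Z$ is defined in (2.1). It consists of the points outside the open Borel orbit and the images of finitely many double covers. Such covers cannot be avoided in general [LR, BBDG2].

The theorem applies to all wonderful varieties and all smooth spherical Fano varieties of split groups. Examples are the varieties of complete quadrics and the other complete symmetric varieties. The Galois action on the geometric Picard group may be nontrivial.

### Previous results

The conjecture was known for the following spherical varieties:

- flag varieties [FMT, P1], toric varieties [BT], and toric bundles over flag varieties [StT];
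- wonderful compactifications of adjoint groups [STT, GMO];
- certain wonderful compactifications of $G/H$ with $H$ a semisimple maximal connected subgroup and finitely many rational orbits [GO];
- those that are also bi-equivariant compactifications of unipotent groups [CT1, ShT], and individual examples such as those in [DG, LR].

The most recent general progress is due to Blomer, Brüdern, Derenthal and Gagliardi [BBDG1, BBDG2]. They completed the case of split smooth spherical Fano threefolds over $\mathbb Q$, and treated a class of higher-dimensional varieties for groups of semisimple rank one. For arbitrary rational varieties with big anticanonical class, the conjecture is false [LT].

Several of these results give error terms, other polarizations or non-split groups for their special classes. Theorem A gives none of these. For other polarizations we prove only the predicted upper bound (Corollary C).

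### Method

Let $U$ be a maximal unipotent subgroup of $G$. We first average the counting function over the compact space $U(\mathbb A)/U(F)$, in the spirit of [DRS, EM]. This gives a weighted sum over a torus, which we evaluate with quadratic character sums (§§3–5).

We then show that the averaging can be removed (§6). Any limit of the counting measures is $G(F)$-invariant, and we prove that this invariance and the known $U$-average determine it.

We write $[L]=L(\mathbb A)/L(F)$, with its invariant probability measure, and $g\mu$ for the push-forward of a measure. The letters $\delta$ and $C$ denote small and large positive constants.

## 2. Geometry and heights

### 2.1 The open orbit

Passing to a finite cover, assume $G=G_0\times G'$, with $G_0$ a split torus and $G'$ simply connected. Let $B=TU$ be a split Borel subgroup. Let $X^\circ\subset X^\bullet$ be the open orbits of $B$ and $G$.

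By Rosenlicht [Ro], $X^\circ\cong T_X\times\mathbf A^s$ over $F$, where $T_X$ is a split quotient torus of $T$, of dimension $l$ say. The fibres $X_t$ of the projection $\pi:X^\circ\to T_X$ are the $U$-orbits. Fix $x_0\in X^\circ(F)$ with $\pi(x_0)=1$, and let $H$ be its stabilizer in $G$. Let $M$ be the character lattice of $T_X$, and put $\pi^\chi=\chi\circ\pi$ for $\chi\in M$.

Let $D_j$ ($j\in J$) be the $F$-irreducible components of $X\setminus X^\circ$, and let $F_j$ be the field of constants of $D_j$. Put $\nu_j(\chi)=\operatorname{ord}_{D_j}\pi^\chi$. There is an exact sequence
$$0\to M\to\mathbb Z^J\to\operatorname{Pic}X\to0 .$$
As $X$ is rational, $\operatorname{Pic}X$ is torsion-free. Hence $\nu:\mathbb G_m^J\to T_X$, $y\mapsto\prod\nu_j(y_j)$, is a split surjection with kernel $T_0\cong\mathbb G_m^\rho$. The same sequence over $\bar F$ gives
$$L(z):=L(z,\operatorname{Pic}X_{\bar F})=\zeta_F(z)^{-l}\prod_j\zeta_{F_j}(z).$$

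The $D_j$ generate the effective cone, and $-K_X=\sum\kappa_jD_j$ with all $\kappa_j\ge1$ [Br]. Put
$$\mathfrak a=\operatorname{Hom}(\operatorname{Pic}X,\mathbb R)=\Big\{\alpha\in\mathbb R^J:\sum\alpha_j\nu_j=0\Big\},\qquad \mathcal C=\mathfrak a\cap\mathbb R_{\ge0}^J,\qquad \kappa(\alpha)=\sum\kappa_j\alpha_j .$$
Normalize $d\alpha$ by the lattice $\operatorname{Hom}(\operatorname{Pic}X,\mathbb Z)$. Then $\alpha(X)=\frac1{(\rho-1)!}\int_{\mathcal C}e^{-\kappa(\alpha)}d\alpha$.

### 2.2 The boundary

Let $\mathcal N_j$ be the normal bundle of $D_j$ minus its zero section, taken over the smooth locus of $X\setminus X^\circ$. The leading terms of the functions $\pi^\chi$ along $D_j$ define a $B$-equivariant morphism $\ell_j:\mathcal N_j\to T_X$. Since $B$ is transitive on $T_X$, this morphism is smooth and surjective, and the components of its fibres form a finite étale cover of $T_X$.

**Lemma 1.** *There is a partition $J=J_1\sqcup J_2$ such that:*

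- *for $j\in J_1$ the cover is $T_X\times\operatorname{Spec}F_j$;*
- *for $j\in J_2$ we have $F_j=F$, and the cover is $z^2=c_j\chi_j(t)$, where $c_j\in F^\times$, $\chi_j\in M\setminus2M$, and $\nu_j(\chi_j)$ is even.*

*Proof.* Work over $\bar F$. Let $D$ be a boundary component, and let $d$ be the number of components of a fibre of $\mathcal N_D\to T_X$. We show that $d\le2$, and that $D$ is defined over $F$ if $d=2$.

If $D$ is $G$-stable, the local structure theorem [Ti, §29] identifies an open set meeting $D$ with the product of an affine space and a toric $T_X$-variety. So $d=1$.

Otherwise $D$ meets $PX^\circ=P/H_P$ for some minimal parabolic $P\supsetneq B$, where $H_P=H\cap P$. The group $H_P$ has a dense orbit on $B\backslash P=\mathbf P^1$, whose complement has at most two points. The divisor $D$ corresponds to an orbit $O$ in this complement. If $|O|=2$, then $D$ is the only boundary component meeting $PX^\circ$, so it is defined over $F$. It remains to prove $d\le|O|$.

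Consider the $T$-torsor $Q=U\backslash P\to\mathbf P^1$. Over the dense orbit, $\pi$ induces a map $\tilde\pi$ to $T_X$ whose fibres are $H_P$-orbits. Choose a coordinate $z$ with $0\in O$, and let $H_0\subset H_P$ be the stabilizer of $0$. Then $d$ is the number of $H_0$-orbits on the components of a fibre of the leading term of $\tilde\pi$ along $z=0$.

Suppose the complement of the dense orbit is $\{0,\infty\}$. Trivialize $Q$ over $\mathbf A^1$. Then $H_0$ acts by $(t,z)\mapsto(t\,a(h),b(h)z)$, and $\tilde\pi$ is a monomial map on $T\times\mathbb G_m$. So $\tilde\pi$ is identified, $H_0$-equivariantly, with its own leading term. Each fibre consists of at most $[H_P:H_0]=|O|$ orbits of $H_0$.

Suppose the complement is $\{0\}$. A trivialization over $\mathbf P^1\setminus\{0\}$ gives a $T$-valued coordinate $t'$ lifting $\tilde\pi$. The group $H_P$ acts on $t'$ through a homomorphism onto $\ker(T\to T_X)$. The leading term of $t'$ has the form $(t,z)\mapsto t\lambda(z)$ for a cocharacter $\lambda$, and its fibres are connected. So $d=1$.

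Finally, for $j\in J_2$ the function $c_j\chi_j\circ\ell_j$ is a square on $\mathcal N_j$ and is homogeneous of degree $\nu_j(\chi_j)$. So this degree is even. ∎

The thin set in Theorem A is
$$Z=(X\setminus X^\circ)(F)\ \cup\ \bigcup_{j\in J_2}\{x\in X^\circ(F):c_j\pi^{\chi_j}(x)\in F^{\times2}\}.\tag{2.1}$$

For $i\in J_2$ let $e_{ij}\in\{0,1\}$ be the parity of $\nu_j(\chi_i)$, and put $d_i(y)=c_i\prod_jy_j^{e_{ij}}$. Then $e_{ii}=0$. No row $(e_{ij})_j$ vanishes, because $M$ is saturated in $\mathbb Z^J$.

**Lemma 2.** *Let $I\subset J_2$. Consider the $J\times J$ matrix with rows $(e_{ij})_j$ for $i\in I$ and zero rows otherwise. If it is symmetric, then $I=\emptyset$.*

*Proof.* Modulo $2$ the matrix is alternating, with rows in $M/2M$. So it equals $\sum_n(\phi_n\otimes\phi_n'+\phi_n'\otimes\phi_n)$, where the $\phi_n,\phi_n'\in M$ are independent modulo $2$. Consider the sum of quaternion classes $\sum_n(\pi^{\phi_n},\pi^{\phi_n'})\in\operatorname{Br}X^\circ_{\bar F}$.

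Its residue along $D_i$ is trivial for $i\notin I$. For $i\in I$ it is the leading coefficient of $\pi^{\chi_i}$, which is a square by Lemma 1. By purity the class lies in $\operatorname{Br}X_{\bar F}=0$. But a nonempty sum of this kind is nonzero on $T_X\times\mathbf A^s$, as its residue at a suitable toric valuation shows. So the matrix vanishes. ∎

### 2.3 All heights at once

Choose adelic metrics on a basis of $\operatorname{Pic}X$ that induce the given metric on $-K_X$. Let $s_j$ be sections with divisors $D_j$, normalized so that $\prod_js_j^{\nu_j(\chi)}=\pi^\chi$. Put
$$\lambda_v(x)=(-\log\|s_j(x)\|_v)_j\in\mathbb R^J .$$
The logarithmic heights define $h:X(F)\to\mathfrak a$. We have $h=\sum_v\lambda_v$ on $X^\circ(F)$, and $\mathsf H=e^{\kappa(h)}$.

Fix an even integer $k$ such that $k$ times every cocharacter of $T_X$ lifts to $T$. Throughout, $S$ is any sufficiently large finite set of places. In particular, $\mathcal O_S$ is principal, $k$ is a unit in it, the $F_j$ are unramified outside $S$, and all our data have good reduction outside $S$. For a prime $\mathfrak p$ we write $q=N\mathfrak p$.

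Normalize Haar measures on the $F_v$ so that $\mathbb A/F$ and all $\mathcal O_{\mathfrak p}$ have volume $1$. Let $\omega$ be the top form with $\omega^{-1}=\prod s_j^{\kappa_j}$. Then
$$\tau_v=e^{-\kappa(\lambda_v)}|\omega|_v,\qquad \tau=L_S^*(1)\prod_{v\in S}\tau_v\prod_{\mathfrak p\notin S}L_{\mathfrak p}(1)^{-1}\tau_{\mathfrak p},$$
where $*$ denotes the leading coefficient.

Choose $G$-linearized line bundles forming a basis of $\operatorname{Pic}X\otimes\mathbb Q$, one of them $K_X$ with its natural linearization. Define a continuous cocycle $c:G(\mathbb A)\times X(\mathbb A)\to\mathfrak a$ on this basis by
$$c(g,x)(\mathcal L)=\sum_v\log\frac{\|\ell_v\|_v}{\|g_v\ell_v\|_v},\qquad 0\ne\ell_v\in\mathcal L_{x_v}.$$
It vanishes on $G(\mathcal O_{\mathfrak p})$ for $\mathfrak p\notin S$. The group $G(\mathbb A)$ acts on
$$\mathcal E=X(\mathbb A)\times\mathfrak a\qquad\text{by}\qquad g(x,\alpha)=(gx,\alpha+c(g,x)),$$
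and it preserves the measure $m=e^{\kappa(\alpha)}\,d\tau\,d\alpha$. For rational $\gamma$ and $x$ we have $\gamma(x,h(x))=(\gamma x,h(\gamma x))$.

For $\beta\in\mathfrak a$ put
$$N_\beta=e^{-\kappa(\beta)}\sum_{x\in X(F)\setminus Z}\delta_{(x,\,h(x)-\beta)} .$$
We say that $\beta\to\infty$ *in the interior* if $\min\beta_j\to\infty$ and $\max\beta_j/\min\beta_j$ stays bounded. We prove the following multi-height statement, of the kind proposed in [P3].

**Theorem B.** *Let $\varphi\in C_c(\mathcal E)$.*

*(a) $N_\beta(\varphi)$ is bounded uniformly in $\beta\in\mathfrak a$.*

*(b) $N_\beta(\varphi)\to m(\varphi)$ as $\beta\to\infty$ in the interior.*

*Theorem B implies Theorem A.* We may assume $f\ge0$. Let $\eta\in C_c(\mathfrak a)$ be nonnegative, of integral $1$, and supported where $|\kappa|\le\varepsilon$. The sum in Theorem A lies between the two integrals
$$\int_{\kappa(\beta)\le\log R\pm\varepsilon}e^{\kappa(\beta)}N_\beta(f\otimes\eta)\,d\beta .$$
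The coordinates of $h$ are bounded below on $X^\circ(F)$, so the integrand is supported in a translate of $\mathcal C$. Moreover
$$\int_{\beta\in\mathcal C,\ \kappa(\beta)\le\log R}e^{\kappa(\beta)}d\beta\sim\alpha(X)R(\log R)^{\rho-1}.$$
By (a), restricting to a large closed subcone of the interior of $\mathcal C$ changes our integrals by an arbitrarily small multiple of $R(\log R)^{\rho-1}$. Apply (b) on this subcone, and let $\varepsilon\to0$. ∎

**Corollary C.** *Let $\mathcal L$ be a big line bundle with Batyrev–Manin invariants $a,b$. The number of $x\in X(F)\setminus Z$ of $\mathcal L$-height at most $R$ is $O(R^a(\log R)^{b-1})$.*

*Proof.* By (a), the number is $O(\int e^{\kappa(\beta)}d\beta)$, the integral being over $\beta\in\mathcal C$ with $\beta(\mathcal L)\le\log R+O(1)$. The class $a\mathcal L+K_X$ is nonnegative on $\mathcal C$ and vanishes on a face of dimension $b$. Triangulate $\mathcal C$ and integrate. ∎

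## 3. Local densities

Write $\omega=\omega_t\wedge dt/t$, where $dt/t$ is the standard invariant form on $T_X$. Then $\omega_t$ is a $U$-invariant form on $X_t$.

Let $\mathfrak p\notin S$, and let $y\in(\mathcal O_{\mathfrak p}\setminus0)^J$ have valuation vector $n$. Put $|n|=\sum n_j$ and $t=\nu(y)$, and define
$$W_{\mathfrak p}(y)=q^{|n|-\kappa(n)}\,|\omega_t|\big(\{x\in X_t(F_{\mathfrak p}):\lambda_{\mathfrak p}(x)=n\log q\}\big).$$
Let $\overline W_{\mathfrak p}(n)$ be its mean over all $y$ with valuation vector $n$. Let $r_j(\mathfrak z)$ be the number of ideals of $F_j$ with relative norm $\mathfrak z$. Define
$$W^0_{\mathfrak p}(y)=\begin{cases}1&\text{if }n=0,\\ r_j(\mathfrak p)&\text{if }|n|=n_j=1,\ j\in J_1,\\ 1+\big(\frac{d_j(y)}{\mathfrak p}\big)&\text{if }|n|=n_j=1,\ j\in J_2,\\ 0&\text{if }|n|\ge2.\end{cases}$$

**Lemma 3.** *The function $W_{\mathfrak p}$ is invariant under $(\mathcal O_{\mathfrak p}^{\times k})^J$, it equals $1$ when $n=0$, and*
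$$\overline W_{\mathfrak p}(n)=q^{|n|}(1-1/q)^{-l}\,\tau_{\mathfrak p}(\lambda_{\mathfrak p}=n\log q).\tag{3.1}$$
*For some $\delta>0$,*
$$\sum_nq^{-(1-\delta)|n|}\max_{v_{\mathfrak p}(y)=n}|W_{\mathfrak p}(y)-W^0_{\mathfrak p}(y)|\ll q^{-5/4}.\tag{3.2}$$

*Proof.* The invariance comes from the action of $T(\mathcal O_{\mathfrak p})$. For $n=0$ the set being measured is $\mathcal O_{\mathfrak p}^s$. Formula (3.1) is Fubini's theorem.

Let $|n|=n_j=1$, and fix a uniformizer $\varpi$. A point with $\lambda_{\mathfrak p}=n\log q$ determines a point of $\mathcal N_j(\mathbb F_q)$, and each point of $\mathcal N_j(\mathbb F_q)$ arises from a set of $\tau_{\mathfrak p}$-measure $q^{-\dim X-1}$. Hence $W_{\mathfrak p}(y)$ is $q^{-s}$ times the number of $\mathbb F_q$-points in the fibre of $\ell_j$ over the reduction of $t/\nu_j(\varpi)$. Lemma 1 and the Lang–Weil estimate give $W_{\mathfrak p}=W^0_{\mathfrak p}+O(q^{-1/2})$.

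For $|n|\ge2$, the invariance gives $W_{\mathfrak p}\le k^{|J|}\overline W_{\mathfrak p}$. The set where $|n|\ge2$ has $\tau_{\mathfrak p}$-measure $O(q^{-2})$. Denef's formula on a log resolution of the boundary (see [CT2]) gives $\int q^{4\delta|n|}d\tau_{\mathfrak p}\ll1$ for small $\delta$. By Hölder's inequality, $\int_{|n|\ge2}q^{\delta|n|}d\tau_{\mathfrak p}\ll q^{-3/2}$. Now use (3.1). ∎

## 4. Character sums

Let $\Lambda=(\mathcal O_S\setminus0)/\mathcal O_S^{\times k}$, and let $|z|$ be the norm of the ideal $z\mathcal O_S$. Put $F_S=\prod_{v\in S}F_v$. The letter $\psi$ denotes a character of the compact group $F_S^\times/\mathbb R_{>0}\mathcal O_S^{\times k}$, or a $J$-tuple of such characters. Implied constants may depend on $\psi$.

For coprime $z,z'$, quadratic reciprocity reads
$$\Big(\frac z{z'}\Big)\Big(\frac{z'}z\Big)=\prod_{v\in S}(z,z')_v .$$
In each variable, the right side is one of finitely many characters $\psi$. Below, $r$ and $r'$ denote either $1$ or one of the $r_j$.

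**Lemma 4.** *(i) Let $\xi$ be a character modulo $\mathfrak q\subset\mathcal O_S$ of order dividing $k$. Assume that $\xi$ is non-principal, or that $r=1$ and $\psi\ne1$. Then for $Q\in\Lambda$,*
$$\sum_{|z|\le A,\ (z,Q)=1}r(z)\psi(z)\xi(z)\ll A^{1-\delta}(N\mathfrak q)^C\sigma(Q),\qquad\sigma(Q)=\prod_{\mathfrak p\mid Q}(1+q^{-1/2}).$$
*The same bound holds for the sum over squarefree $z$.*

*(ii) If $f,f'$ are supported on squarefree elements, with $|f|\le r$ and $|f'|\le r'$, then*
$$\sum_{|z|\le A,\ |z'|\le A'}f(z)f'(z')\Big(\frac z{z'}\Big)\ll AA'\min(A,A')^{-\delta}.$$

*Proof.* (i) The sum vanishes unless $\psi\xi$ is trivial on $\mathcal O_S^\times$. In that case $\psi\xi$ is a Hecke character. Its composite with the relevant norm has an entire $L$-function, since $F_j/F$ is unramified outside $S$. The Dirichlet series of the sum is this $L$-function times a factor that is $O(\sigma(Q)\sigma(\mathfrak q))$ in real part at least $3/4$. Apply the convexity bound and Perron's formula.

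(ii) This is a standard argument; compare [FIMR]. Call the sum $\Sigma$. By reciprocity we may assume $A\ge A'$. Cauchy's inequality over squarefree $z$, with weight $r(z)$, and part (i) give
$$|\Sigma|^2\ll A\big(AA'^{1+\varepsilon}+A^{1-\delta}A'^{C}\big).$$
This suffices when $A\ge A'^{C_1}$ for a large constant $C_1$.

Otherwise, Hölder's inequality with a large exponent $n$ gives
$$|\Sigma|^n\ll A^{n-1+\varepsilon}\sum_{|z''|\le A'^n}\Big|\sum_{|z|\le A}\theta(z)\Big(\frac z{z''}\Big)\Big|,$$
where $\theta$ is bounded and supported on squarefree elements. Apply Cauchy's inequality in $z''$, and then (i). If $n$ is large, the diagonal dominates, so $|\Sigma|^n\ll A^{n-1/2+\varepsilon}A'^n$. ∎

Put $W=\prod_{\mathfrak p\notin S}W_{\mathfrak p}$ and $\overline W=\prod_{\mathfrak p\notin S}\overline W_{\mathfrak p}$. These are functions on $\Lambda^J$. Call $y$ *regular* if no $d_i(y)$, $i\in J_2$, is a square in $F$. Write $y\le Y$ if $|y_j|\le Y_j$ for all $j$, and put $\|y\|=\prod|y_j|$ and $\|Y\|=\prod Y_j$.

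**Proposition 5.** *Uniformly in $Y\in\mathbb R_{>0}^J$:*

*(a) the sum of $W(y)$ over regular $y\le Y$ is $O(\|Y\|)$;*

*(b) the sum over irregular $y\le Y$ is $O_\varepsilon(\|Y\|^{1+\varepsilon}(\min Y_j)^{-\delta})$.*

*(c) Let $\psi$ be trivial on $T_0(F_S)$. If all $Y_j\to\infty$ with the ratios $\log Y_i/\log Y_j$ bounded, then*
$$\sum_{y\le Y}W(y)\psi(y)=\mathfrak c\int_{y\le Y}\psi(y)\,dy+o(\|Y\|).$$
*The integral is over $(F_S^\times/\mathcal O_S^{\times k})^J$ with additive Haar measure, and*
$$\mathfrak c=\zeta_{F,S}^*(1)^{-\rho}L_S^*(1)\prod_{\mathfrak p\notin S}L_{\mathfrak p}(1)^{-1}\tau_{\mathfrak p}(X(F_{\mathfrak p})).$$

*Proof.* **Expansion.** Write $W_{\mathfrak p}=W^0_{\mathfrak p}+(W_{\mathfrak p}-W^0_{\mathfrak p})$. For each valuation vector, expand the second term in characters of $(\mathcal O_{\mathfrak p}^\times/\mathcal O_{\mathfrak p}^{\times k})^J$. Now multiply out over $\mathfrak p$.

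The resulting terms are indexed by pairs $(w,\xi)$. Here $w$ is a tuple of fixed generators of ideals, and $\xi$ is a tuple of characters modulo the radical of $\prod w_j$. By (3.2), their coefficients satisfy
$$\sum_{w,\xi}|E(w,\xi)|\,\|w\|^{-1+\delta}<\infty.\tag{4.1}$$
Expanding also the factors $1+(d_j(y)/\mathfrak p)$, we obtain
$$W(y)=|\Lambda^\times|^{-|J_2|}\sum_{w,\xi}E(w,\xi)\sum_{y_j=w_ja_jb_j}\ \prod_{j\in J}\xi_j(a_jb_j)r_j(a_j)\prod_{i\in J_2}\Big(\frac{d_i(y)}{b_i}\Big).\tag{4.2}$$
Here $b_j=1$ for $j\in J_1$. The *variables* $a_j$ ($j\in J$) and $b_j$ ($j\in J_2$) are squarefree elements of $\Lambda$, coprime to each other and to $\prod w_j$. The terms in which $\xi$ is principal and all $b_j$ are units add up to $\overline W(y)$.

As in [FK], we call $b_i$ and $a_j$ *linked* if $e_{ij}=1$, and we call $b_i$ and $b_j$ linked if $e_{ij}\ne e_{ji}$. Reciprocity gives two facts.

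- As a function of two linked variables, the summand has the form in Lemma 4(ii).
- As a function of one variable, it has the form in Lemma 4(i). The modulus divides the product of the $w_j$ and the variables linked to that variable.

**Proof of (b).** If $d_i(y)$ is a square and $e_{ij}=1$, then $a_jb_j$ is a unit. For given $(w,\xi)$, these terms contribute $O(|E(w,\xi)|\,\|Y\|^\varepsilon\prod_{j'\ne j}Y_{j'}/|w_{j'}|)$. Multiply by $(Y_j/|w_j|)^{1-\delta}\ge1$ and use (4.1).

**Proof of (a).** Fix $(w,\xi)$. Divide the sum into boxes, in which each variable either is a fixed unit or has norm in a dyadic range $[A,2A)$ with $A\ge2$. Units have size $1$. Regularity is constant on each box, by the observation just made.

Let $A_j,B_j$ be the sizes of $a_j,b_j$, and let $V$ be the product of all sizes. Put $K=\max_{j\in J_2}\min(A_j,B_j)$, with $K=1$ if $J_2=\emptyset$. We claim that the sum over the part $y\le Y$ of a regular box, twisted by $\psi$, is
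$$\ll V\min(1,\|w\|^CK^{-\delta}).\tag{4.3}$$

The bound $V$ is trivial. Let $j$ attain the maximum defining $K$, and fix a small $\theta>0$. If $a_j$ or $b_j$ is linked to a variable of size at least $K^\theta$, apply Lemma 4(ii) to that pair.

Otherwise, fix all variables except $a_j$ and $b_j$. The characters carried by these two variables have moduli of norm $O(\|w\|K^{2|J|\theta})$. Their quotient is $(d_j(y)/\,\cdot\,)$, which is nontrivial by regularity. So Lemma 4(i), with $r=1$, applies to at least one of them. Sum the remaining variables trivially, using $\sum_{|z|\le A}r(z)\sigma(z)\ll A$. This proves (4.3).

The sum of $V$ over the boxes with a given $K$ is $O(\|Y\|\,\|w\|^{-1}(\log2K)^{|J|})$. Summing (4.3) over dyadic $K$ therefore gives $O(\|Y\|\,\|w\|^{-1+\varepsilon})$. Now (4.1) gives (a).

**Proof of (c).** Irregular $y$ are negligible by (b). The bounds just proved allow us to restrict to finitely many $(w,\xi)$ and to bounded $K$, at the cost of an arbitrarily small multiple of $\|Y\|$.

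We may therefore fix $(w,\xi)$, a subset $I\subset J_2$, the values of $a_j$ for $j\in I$, and the values of $b_j$ for $j\notin I$. One free variable remains for each $j$, of length $\asymp Y_j$. Terms in which some free variable is bounded contribute $o(\|Y\|)$, so we may ignore regularity.

If two free variables are linked, the sum is $o(\|Y\|)$ by Lemma 4(ii). If none are linked, the matrix in Lemma 2 is symmetric, so $I=\emptyset$. If in addition $\xi$ is non-principal or some $b_i$ is not a unit, then some $a_j$ carries a non-principal residue character. This uses the coprimality conditions and the fact that no row $(e_{ij})_j$ vanishes. Lemma 4(i) again gives $o(\|Y\|)$. Hence we may replace $W$ by $\overline W$.

The function $\overline W$ depends only on ideals, so we may assume that $\psi$ is trivial on units. By (3.2), $\overline W$ is the Dirichlet convolution of $\bigotimes r_j$ with a function $g$ satisfying $\sum|g(\mathfrak z)|/\|\mathfrak z\|<\infty$. For $\psi=1$, its mean value is
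$$\prod_j\frac{\zeta^*_{F_j,S}(1)}{\zeta^*_{F,S}(1)}\ \prod_{\mathfrak p\notin S}\Big(\prod_j\zeta_{F_j,\mathfrak p}(1)^{-1}\sum_n\overline W_{\mathfrak p}(n)q^{-|n|}\Big).$$
This equals $\mathfrak c$, by (3.1) and $|J|=l+\rho$.

For general $\psi$, the mean value is zero unless each $\psi_j$ is trivial on norms of ideals of $F_j$. We show that this forces $\psi=1$. Write $\psi=\psi'\circ\nu$. Given $t\in T_X(F)$, choose $x\in X_t(F)$. The intersection ideal of $x$ with the model of $D_j$ is a norm from $F_j$, and $t=\nu(y)$ for suitable generators $y_j$ of these ideals. Hence $\psi'(t)=1$. Since $T_X(F)$ is dense in $T_X(F_S)$, we get $\psi=1$. ∎

## 5. The unipotent average

Define $N^\circ_\beta$ and $N^\bullet_\beta$ like $N_\beta$, but summing over $X^\circ(F)$ and $X^\bullet(F)$. For a $U(F)$-invariant measure $\mu$ on $\mathcal E$, put $\mu^U=\int_{[U]}u\mu\,du$.

**Proposition 6.** *Let $\varphi\in C_c(\mathcal E)$. Then $N_\beta^U(\varphi)$ is bounded uniformly in $\beta$. Both $N_\beta^U(\varphi)$ and $(N^\circ_\beta)^U(\varphi)$ tend to $m(\varphi)$ as $\beta\to\infty$ in the interior.*

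*Proof.* By approximation, and after enlarging $S$, we may assume that $\varphi$ depends only on $(x_S,\alpha)$. Put $\varphi'=e^{\kappa(\alpha)}\varphi$, $\lambda_S=\sum_{v\in S}\lambda_v$ and $\tau_S=\prod_{v\in S}\tau_v$.

Unipotent groups have trivial Galois cohomology and Tamagawa number $1$. So averaging over $[U]$ turns the sum over $X_t(F)$ into the integral over $X_t(\mathbb A)$ against $|\omega_t|$. Decompose this integral according to the values of $\lambda_{\mathfrak p}$ for $\mathfrak p\notin S$. These values, together with $t$, are parametrized by $y\in(\mathcal O_S\setminus0)^J/T_0(\mathcal O_S)$. We obtain
$$(N^\circ_\beta)^U(\varphi)=\sum_{y\bmod T_0(\mathcal O_S)}\frac{W(y)}{\|y\|}\Psi(y/\tilde\beta),\tag{5.1}$$
where $\tilde\beta\in T_0(F_S)$ is the positive real element with $\log|\tilde\beta|=\beta$, and
$$\Psi(y)=\int_{X_{\nu(y)}(F_S)}\varphi'\big(x,\lambda_S(x)+\log|y|\big)\,e^{-\kappa(\lambda_S(x))}\,|\omega_{\nu(y)}| .$$
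Restricting (5.1) to regular $y$ gives $N^U_\beta(\varphi)$.

**Upper bounds.** For an integer vector $\mathbf n=(n_{j,v})_{j\in J,v\in S}$, let $\Omega_{\mathbf n}\subset X^\circ(F_S)$ be the set where $\lambda_{j,v}\in[n_{j,v},n_{j,v}+1)$. Let $\Omega^+_{\mathbf n}$ be the set where $|\lambda_{j,v}-n_{j,v}|\le C$. Translating by a compact neighbourhood of $1$ in $T(F_S)$ and integrating, we get, uniformly in $t$,
$$\int_{X_t(F_S)\cap\Omega_{\mathbf n}}e^{-\kappa(\lambda_S)}|\omega_t|\ll\tau_S(\Omega^+_{\mathbf n}).$$
Also $\sum_{\mathbf n}e^{\delta|\mathbf n|}\tau_S(\Omega^+_{\mathbf n})<\infty$, where $|\mathbf n|=\sum|n_{j,v}|$. This holds because small negative powers of $\prod_j\|s_j\|_v$ are integrable.

In the contribution of $\Omega_{\mathbf n}$ to (5.1), we have $|y_j|\asymp\exp(\beta_j-\sum_vn_{j,v})$. Moreover $\nu(y)$ lies in a translate of a fixed compact set, so each class in $\Lambda^J$ occurs $O(1)$ times. By Proposition 5(a), the regular $y$ contribute $O(\tau_S(\Omega^+_{\mathbf n}))$. By Proposition 5(b), the others contribute
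$$\ll\tau_S(\Omega^+_{\mathbf n})\,e^{\delta|\mathbf n|}\exp(\varepsilon\max\beta_j-\delta\min\beta_j).$$
This proves the uniform bound and shows that irregular $y$ are negligible in the limit. It also reduces the limit statement to functions $\varphi$ with compact support in $X^\circ(F_S)\times\mathfrak a$.

**Main term.** For such $\varphi$, the function $\Psi$ is continuous, compactly supported modulo $T_0(\mathcal O_S)$, and invariant under the norm-one subgroup of $T_0(F_S)$. Periodize it to a compactly supported function on $(F_S^\times/\mathcal O_S^{\times k})^J$.

Approximate this function uniformly by linear combinations of products of characters $\psi$, trivial on $T_0(F_S)$, with indicator functions of boxes in $(|y_j|)_j$. Proposition 5 shows that (5.1) tends to
$$\mathfrak c\int_{(F_S^\times)^J/T_0(\mathcal O_S)}\Psi(y)\frac{dy}{\|y\|}=\mathfrak c\,\zeta^*_{F,S}(1)^\rho\iint\varphi'\,d\tau_S\,d\alpha=m(\varphi).$$
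Here we used that the norm-one part of $F_S^\times/\mathcal O_S^\times$ has volume $\zeta_{F,S}^*(1)$. ∎

Since $[U]$ is compact, for each $\varphi\ge0$ there is $\varphi^+\in C_c(\mathcal E)$ such that $\mu(\varphi)\le\mu^U(\varphi^+)$ for every $U(F)$-invariant positive measure $\mu$. This proves Theorem B(a). It also shows that $N^\circ_\beta-N_\beta\to0$ as $\beta\to\infty$ in the interior.

## 6. Removing the average

Let $\beta\to\infty$ in the interior along a sequence. Finitely many $G(F)$-translates of $X^\circ$ cover $X^\bullet$, so the measures $N^\bullet_\beta$ are locally bounded. Passing to a subsequence, we have vague limits $N^\bullet_\beta\to\mu$ and $N^\circ_\beta\to\mu^\circ$. They satisfy:

1. $\mu$ is $G(F)$-invariant, and is at most a finite sum of $G(F)$-translates of $\mu^\circ$.
2. $(\mu^\circ)^U=m$.
3. For any place $v$, the measure $\mu^\circ$ is the restriction of $\mu$ to the open set $\{x_v\in X^\circ\}$.

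For the third property, note that the complement of this open set is $U(\mathbb A)$-invariant and $m$-null, hence $\mu^\circ$-null. Theorem B(b) will follow once we prove $\mu=m$.

We will disintegrate several invariant measures. By [Zi, Proposition B.5], an almost everywhere equivariant Borel map can be modified on a null set so that it is exactly equivariant on an invariant conull set. We always make this modification.

### 6.1 The average over $G'$

**Lemma 7.** $\int_{[G']}g\mu\,dg\le m$.

*Proof.* Let $\varphi\ge0$ have compact support in $\{x_v\in X^\circ\}$. For $t\in(T\cap G')(\mathbb A)$, properties 2 and 3 give
$$\int_{[U]}(tu\mu)(\varphi)\,du=m(\varphi).$$
Let $t\to\infty$ along a regular real ray that expands $U$. The horospheres $t[U]$ equidistribute in $[G']$, by mixing [KM] and strong approximation. The function $g\mapsto(g\mu)(\varphi)$ is continuous and nonnegative, so its integral is at most $m(\varphi)$.

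Thus the inequality holds on $\{x_v\in X^\circ\}$. By invariance it holds on $\{x_v\in X^\bullet\}$, which carries both measures. ∎

### 6.2 Subvarieties have measure zero

In this subsection and the next, we restrict scalars and regard $G,B,H,X$ as defined over $\mathbb Q$. Fix a Galois number field $F'\supset F$ that splits $G$ and $H^0$. Let $\mathcal P$ be the set of primes that split completely in $F'$, and fix an embedding $F'\to\mathbb Q_w$ for each $w\in\mathcal P$.

Call $w\in\mathcal P$ *good* for $x\in X(\mathbb A)$ if $x_w\in G(\mathbb Q_w)x_0$. By Lang–Weil, $\tau_w(G(\mathbb Z_w)x_0)\gg1$. So $\tau$-almost every $x$ has infinitely many good primes.

**Lemma 8.** *For every prime $p$ and every proper closed $\mathbb Q$-subvariety $Y\subset X$, the set $\{x_p\in Y(\mathbb Q_p)\}$ is $\mu$-null.*

*Proof.* Take an irreducible counterexample $Y$ of least dimension. Let $\mu_Y\ne0$ be the restriction of $\mu$ to this set, and let $P$ be the stabilizer of $Y$ in $G$. By minimality, distinct rational translates of $Y$ meet in null sets. Hence
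$$\sum_{\gamma\in G(\mathbb Q)/P(\mathbb Q)}\gamma\mu_Y\le\mu.\tag{6.1}$$
The set $\{x_p\in Y\}$ is $m$-null, so by Lemma 7 it is not $G'(\mathbb A)$-invariant. Thus $G'\not\subset P$.

By Chevalley's theorem, $P$ is the stabilizer of a line $\mathbb Q\mathbf v$ in a rational representation $V$. Using an adelic norm, put $\Theta(g)=\log\|g\mathbf v\|$. By the product formula, $\Theta$ is a function on $G(\mathbb A)/P(\mathbb Q)$.

**Step 1: recurrence.** The argument is in the spirit of [Mo]. Let $\zeta:G(\mathbb A)\to\mathbb R^d$ record the logarithmic norms of a basis of rational characters. Consider the $G(\mathbb A)$-invariant measure
$$\int_{G(\mathbb A)/P(\mathbb Q)}\delta_g\otimes g\mu_Y\otimes\delta_{\zeta(g)}\,dg\tag{6.2}$$
on $G(\mathbb A)/P(\mathbb Q)\times\mathcal E\times\mathbb R^d$. By (6.1) and Lemma 7, its projection to $\mathcal E\times\mathbb R^d$ is at most a constant times $m\otimes\mathrm{Leb}$.

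Disintegrate it with respect to $m\otimes\mathrm{Leb}$. This gives an equivariant family of uniformly bounded measures $\sigma_{x,\alpha}$ on $G(\mathbb A)/P(\mathbb Q)$, where now $\alpha\in\mathfrak a\times\mathbb R^d$. Put
$$\Sigma_x=\int\sigma_{x,\alpha}\otimes\delta_\alpha\,d\alpha .$$
For almost every $x$, this measure is invariant under the stabilizer of $x$ in $G(\mathbb A)$. It is finite on sets where $\alpha$ is bounded.

Suppose that $h_n\in G(\mathbb A)$ fix $x$, and that $c(h_n,x)$ and $\zeta(h_n)$ are bounded. Then
$$\Sigma_x\{(g,\alpha):|\Theta(h_ng)|\to\infty\}=0.\tag{6.3}$$
Otherwise the divergence would be uniform on a set of positive measure with $\alpha$ bounded. Its translates by $h_n$ would have constant measure and lie in a fixed set of finite measure, while $|\Theta|\to\infty$ on them. This is impossible.

**Step 2: eigenvectors.** Let $w$ be good for $x$, and write $x_w=ax_0$ with $a\in G(\mathbb Q_w)$. If $\xi\in\operatorname{Lie}H(F')$ generates a unipotent subgroup, apply (6.3) to $h_n=a\exp(w^{-n}\xi)a^{-1}$. It follows that $\xi$ kills $a^{-1}g_w\mathbf v$ for almost every $g$.

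Next, take another good prime $w'$, with $x_{w'}=a'x_0$. Let $\lambda$ be a cocharacter of a fixed split maximal torus of $H_{F'}$, and put
$$h_n=a\lambda(w^n)a^{-1}\cdot a'\lambda(w'^{-n'})a'^{-1},\qquad n'=\lfloor n\log w/\log w'\rfloor .$$
The contributions of the two primes to $c$ and $\zeta$ cancel up to $O(1)$. Let $k_-$ be the least $\lambda$-weight occurring in $a^{-1}g_w\mathbf v$, and let $k_+'$ be the greatest one in $a'^{-1}g_{w'}\mathbf v$. Then
$$\Theta(h_ng)=(k_+'-k_-)\,n\log w+O(1).$$
So $k_-=k_+'$ almost everywhere. Exchanging $w$ and $w'$, we see that both vectors are $\lambda$-eigenvectors of the same weight.

For each $x$, only countably many sequences $h_n$ are needed, since $a$ matters only modulo $H^0(\mathbb Q_w)$. Under (6.2), the point $g^{-1}x$ is distributed according to $\mu_Y$. Hence there is a character $\chi$ of $H^0_{F'}$ such that the following holds on a set of positive $\mu$-measure:

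> whenever $w\in\mathcal P$, $a\in G(\mathbb Q_w)$ and $ax_0=x_w$, the vector $a^{-1}\mathbf v$ is an $H^0$-eigenvector of weight $\chi$.

**Step 3: contradiction.** Since $G'\not\subset P$, the vector $\mathbf v$ has a nonzero image $\mathbf v_1$ in an irreducible quotient $V_1$ of $V_{F'}$ with $\dim V_1>1$. As $H^0$ is spherical, its $\chi$-eigenspace in $V_1$ is a line $F'\mathbf v_\chi$. Therefore the set
$$\mathcal S=\{(x,\alpha)\in\mathcal E:\ a\mathbf v_\chi\in\mathbb Q_w\mathbf v_1\text{ whenever }w\in\mathcal P\text{ and }ax_0=x_w\}$$
has positive $\mu$-measure. Replacing $\mathbf v_1$ by a rational translate, we may assume $\mu^\circ(\mathcal S)>0$.

Let $\eta$ be a highest weight covector of $V_1$, and put $f(a)=\eta(a\mathbf v_\chi)$. This function has a zero on $G$. Otherwise it would be a multiple of a character, forcing $\dim V_1=1$. Now $\tau$-almost every $x$ has the following two properties.

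- We have $f(a)\ne0$ whenever $ax_0=x_w$. Indeed $x_w\in X^\circ$, while the zero set of $f$ maps to a $B$-stable divisor.
- For infinitely many $w\in\mathcal P$ there is $a\in G(\mathbb Z_w)$ with $ax_0=x_w$ and $f(a)\equiv0\pmod w$. Indeed, by Lang–Weil this event has probability $\gg1/w$ for a set of primes of positive density, and the events are independent.

No such $x$ lies in $u\mathcal S$ for any $u\in U(\mathbb A)$. If it did, $a\mathbf v_\chi$ would be proportional to $u_w\mathbf v_1$, and $\eta(u_w\mathbf v_1)=\eta(\mathbf v_1)$. The first property gives $\eta(\mathbf v_1)\ne0$. For large $w$ and $a\in G(\mathbb Z_w)$, both $a\mathbf v_\chi$ and $u_w\mathbf v_1$ are primitive integral vectors. So $f(a)$ is a unit, contrary to the second property.

Thus $(\mu^\circ)^U$ gives positive mass to an $m$-null set. This contradicts property 2. ∎

### 6.3 Unipotent elements of the stabilizer

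Let $G^+$ be the smallest normal subgroup of $G'$ containing all unipotent elements of $H$. It is a product of simple factors of $G'$.

We use the following theorem of Ratner [Ra] and Margulis–Tomanov [MT], in the arithmetic form of Tomanov [To].

> Let $\Gamma\subset G'(\mathbb R\times\mathbb Q_p)$ be a $\{\infty,p\}$-arithmetic lattice, and let $K$ be a closed subgroup generated by unipotent one-parameter subgroups. Every $K$-invariant ergodic probability measure on $G'(\mathbb R\times\mathbb Q_p)/\Gamma$ is the homogeneous measure on an orbit $gP'\Gamma/\Gamma$. Here $P'$ has finite index in $P(\mathbb R\times\mathbb Q_p)$ for a connected $\mathbb Q$-subgroup $P$, and $g^{-1}Kg\subset P'$.

**Lemma 9.** *The measure $\mu$ is $G^+(\mathbb A)$-invariant.*

*Proof.* For $y\in X^\bullet$, let $\mathfrak k_y$ be the span of the Lie algebras of the unipotent subgroups of its geometric stabilizer. The $\mathfrak k_y$ together span $\operatorname{Lie}G^+$. So for each connected $\mathbb Q$-subgroup $P\subset G'$ not containing $G^+$, the set
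$$Y_P=\{y\in X^\bullet:\mathfrak k_y\subset\operatorname{Lie}P\}$$
is a proper subvariety. There are countably many such $P$.

By Lemma 7, we may disintegrate
$$\mathcal J=\int_{[G']}\delta_g\otimes g\mu\,dg=\int_{\mathcal E}\sigma_{\mathbf x}\otimes\delta_{\mathbf x}\,dm(\mathbf x)$$
into an equivariant family of finite measures on $[G']$. By Lemma 8, for almost every $\mathbf x=(x,\alpha)$ and $\sigma_{\mathbf x}$-almost every $g$, we have $g_p^{-1}x_p\notin Y_P$ for all $p$ and all these $P$.

Fix such an $\mathbf x$, and a good prime $p$ for it. Let $K\subset G'(\mathbb Q_p)$ be generated by the unipotent one-parameter subgroups fixing $x_p$. Their Lie algebras span $\mathfrak k_{x_p}$, because the stabilizer is split. The group $K$ fixes $\mathbf x$, so it preserves $\sigma_{\mathbf x}$.

Project $\sigma_{\mathbf x}$ to any finite level away from $\{\infty,p\}$. By strong approximation, this level is a quotient $G'(\mathbb R\times\mathbb Q_p)/\Gamma$. Apply the quoted theorem to the ergodic components. Every point $g$ of a component of type $P$ has a representative with $\mathfrak k_{g_p^{-1}x_p}\subset\operatorname{Lie}P$. Hence almost every component has $P\supset G^+$.

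The group $G^+(\mathbb R)$ is connected and normal, so it preserves these components. This holds at every level, so $\sigma_{\mathbf x}$ is $G^+(\mathbb R)$-invariant.

Thus $\mathcal J$ is invariant under $(n,1)$ for $n\in G^+(\mathbb R)$. It is also invariant under $(n,n)$, and therefore under $(1,n)$. So $ng\mu=g\mu$ for almost all $g$, and by continuity for $g=1$. Finally, $G^+(\mathbb R)G^+(\mathbb Q)$ is dense in $G^+(\mathbb A)$ by strong approximation. ∎

### 6.4 The remaining factors

We return to the ground field $F$. Write $G'=G^+\times G_1\times\dots\times G_n$ with the $G_i$ simple. The image $T_i$ of $H^0$ in $G_i$ contains no nontrivial unipotent element, so it is a torus. It is also spherical, so its dimension is at least the number of positive roots of $G_i$. Hence $G_i\cong\mathrm{SL}_2$ and $T_i$ is a maximal torus.

Let $U_i=U\cap G_i$, and let $\mu_i$ be the average of $\mu$ over $[U_1\times\dots\times U_i]$. Lemma 8 gives $\mu=\mu^\circ$. Lemma 9 and property 2 then give $\mu_n=m$. Since $\mu_0=\mu$, the next lemma completes the proof.

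**Lemma 10.** *If $\mu_i=m$, then $\mu_{i-1}=m$.*

*Proof.* Put $\mu'=\mu_{i-1}$. This measure is $G_i(F)$-invariant, and its average over $[U_i]$ is $m$. Identify $U_i$ with the matrices $u(y)=\begin{pmatrix}1&y\\0&1\end{pmatrix}$. The image $H_i$ of $H$ in $G_i$ is either $T_i$ or its normalizer. We first reduce to two cases.

Suppose $H_i\ne T_i$. Both $H$ and $T_i$ normalize $H^0$, and $N_G(H^0)/H^0$ is commutative [BP]. Commutators of $T_i$ with $H$ fill out $T_i$. So $T_i\subset H$, and then $T_i\subset[H,H]$.

Suppose $H_i=T_i$. Then $T_i$ centralizes $H$, so it acts on $X^\bullet$ by $t*(gx_0)=gtx_0$. This action commutes with $G$ and lifts to an ample $G$-linearized bundle $\mathcal L$. The $G$-modules $H^0(X^\bullet,\mathcal L^b)$ are multiplicity-free, so $T_i$ acts on each irreducible summand by an $F$-character. It therefore preserves the section ring of $X$, and the action extends to $X$. If $T_i$ is not split, these characters are trivial, and so $T_i\subset H$.

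Hence one of the following two cases occurs.

**Case 1: $T_i\subset H$, and every $F$-character of $H$ is trivial on $T_i$.** We use a form of Hooley's argument for roots of congruences [Ho].

Let $\psi$ now be a nontrivial character of $\mathbb A/F$. Then
$$\int_{\mathbb A/F}\psi(y)\,u(y)\mu'\,dy=f\cdot m,$$
where $|f|\le1$ and $f(u(y)\mathbf x)=\psi(y)f(\mathbf x)$. By Fourier expansion, it suffices to show that $f=0$.

Let $\mathfrak p$ be a large prime that splits $T_i$, with uniformizer $\varpi$. Choose $x_1\in G_i(\mathcal O_{\mathfrak p})x_0$ fixed by the diagonal torus of $G_i$. For $a\in G(\mathcal O_{\mathfrak p})$, let $(z_1,z_2)$ be the bottom row of its $G_i$-component. A direct calculation shows that
$$a\longmapsto u\Big(\frac{-1}{z_1z_2}\Big)\,a\,\operatorname{diag}(\varpi^{-1},\varpi)$$
is a Haar-measure-preserving bijection between the subsets $\{v_{\mathfrak p}(z_1)=1\}$ and $\{v_{\mathfrak p}(z_2)=1\}$ of $G(\mathcal O_{\mathfrak p})$.

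Extend this map to an involution $\iota$ of $G(\mathcal O_{\mathfrak p})$ that is the identity elsewhere. Then $\iota(a)x_1=u(y(a))ax_1$, where $y(a)=\mp1/(z_1z_2)$ on the two subsets and $y(a)=0$ elsewhere. The hypothesis on characters gives $c(u(y(a)),ax_1)=0$.

Choose $x_{\mathfrak p}$ at random according to normalized $\tau_{\mathfrak p}$. If it lies in $G(\mathcal O_{\mathfrak p})x_1$, choose a uniformly random lift $a$ and put $y_{\mathfrak p}=y(a)$. Otherwise put $y_{\mathfrak p}=0$. Then $u(y_{\mathfrak p})x_{\mathfrak p}$ has the same law as $x_{\mathfrak p}$. With probability $\gg1/q$, the element $y_{\mathfrak p}$ is uniform in $\varpi^{-1}\mathcal O_{\mathfrak p}^\times$. Hence
$$\mathbb E\Big|\frac{1+\psi(y_{\mathfrak p})}2\Big|\le1-\frac\delta q .$$

Let $\varphi\in C_c(\mathcal E)$ depend only on $(x_S,\alpha)$, and let $\mathcal Q$ be a finite set of such primes outside $S$. For each subset of $\mathcal Q$, apply $u(y_{\mathfrak p})$ at the primes of that subset. This preserves both $m$ and $\varphi$. Averaging over the subsets gives
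$$\Big|\int f\varphi\,dm\Big|=\Big|\mathbb E\int f\varphi\prod_{\mathfrak p\in\mathcal Q}\frac{1+\psi(y_{\mathfrak p})}2\,dm\Big|\le m(|\varphi|)\prod_{\mathfrak p\in\mathcal Q}\Big(1-\frac\delta q\Big).$$
The last product tends to $0$ as $\mathcal Q$ grows. So $f=0$.

**Case 2: $H_i=T_i$ is split.** Moving $x_0$ in $X^\bullet(F)$, assume that $T_i$ is the diagonal torus. Let a scalar $z$ act on $X$ by $\operatorname{diag}(z,z^{-1})*$. This extends the action of $G_i$ to $\mathrm{GL}_2$, and the subgroup $\operatorname{diag}(1,\mathbb G_m)$ fixes $x_0$.

As in §2.3, $\mathrm{GL}_2(\mathbb A)$ acts on $\mathcal E$, preserves $m$, and commutes with the other simple factors. The measures $N_\beta^\bullet$ are $\mathrm{GL}_2(F)$-invariant, and hence so is $\mu'$.

For $\varphi\in C_c(\mathcal E)$, put $\Phi(g)=(g\mu')(\varphi)$. This is a continuous function on $\mathrm{GL}_2(\mathbb A)^1/\mathrm{GL}_2(F)$, with constant term $m(\varphi)$.

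The function $\Phi$ is bounded. Indeed, for $g$ in a Siegel set and $u$ in a compact subset of $U_i(\mathbb A)$, the elements $gug^{-1}$ are bounded. So $|\Phi(g)|\le(gu\mu')(\varphi^+)$ for a fixed $\varphi^+\in C_c(\mathcal E)$, and we integrate over $u$.

Thus $\Phi-m(\varphi)$ is a cuspidal $L^2$-function. In particular $\int g\mu'\,dg=m$. As before, we obtain equivariant probability measures $\sigma_{\mathbf x}$ such that
$$\int\theta\,\Phi\,dg=\int\sigma_{\mathbf x}(\theta)\,\varphi(\mathbf x)\,dm .$$
It suffices to show that $\sigma_{\mathbf x}(\theta)=0$ almost everywhere, for every automorphic form $\theta$ in an irreducible cuspidal representation.

The projection $X^\bullet\to G_i/T_i$ assigns to $x$ two distinct points $b_\pm(x)\in\mathbf P^1$. On $X^\circ$, the function $b_+-b_-$ is a nonconstant unit, so it vanishes along some $D_j$. By Lang–Weil and Borel–Cantelli, almost every $x$ therefore satisfies $b_+(x_{\mathfrak p})\equiv b_-(x_{\mathfrak p})\pmod{\mathfrak p}$ for infinitely many $\mathfrak p$.

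Take such a prime, large enough that $\theta$ is unramified there. Let $K\subset\mathrm{GL}_2(F_{\mathfrak p})$ be the conjugate of $\operatorname{diag}(1,\mathcal O_{\mathfrak p}^\times)$ that has eigenlines $b_\pm(x_{\mathfrak p})$ and fixes $x_{\mathfrak p}$. Since $K$ is compact, it fixes $\mathbf x$. So it preserves $\sigma_{\mathbf x}$.

In the Bruhat–Tits tree, the congruence means that the standard vertex lies at a distance $d\ge1$ from the geodesic joining $b_+$ and $b_-$. Let $o$ be the nearest vertex on that geodesic. The $K$-orbit of the standard vertex fills a proportion $(q-1)/(q+1)$ of the sphere of radius $d$ about $o$.

For fixed $g$, the function $h\mapsto\theta(h^{-1}g)$ on $\mathrm{GL}_2(F_{\mathfrak p})$ becomes, after an unramified unitary twist, a bounded eigenfunction on the tree. Its eigenvalue $\lambda$ satisfies $|\lambda|\le2q^{3/4}$, by Gelbart and Jacquet [GJ]. Its mean on a sphere of radius $d$ is $\omega_d$ times its value at the centre, where
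$$\omega_0=1,\qquad\omega_1=\frac{\lambda}{q+1},\qquad q\,\omega_{d+1}=\lambda\omega_d-\omega_{d-1}.$$
By induction, $|\omega_d|\le2q^{-1/4}$ for all $d\ge1$ when $q$ is large. Hence
$$|\sigma_{\mathbf x}(\theta)|\le\sup_g\Big|\int_K\theta(hg)\,dh\Big|\ll q^{-1/4}\|\theta\|_\infty .$$
Letting $q\to\infty$ gives $\sigma_{\mathbf x}(\theta)=0$. So $\Phi$ is constant, and $\mu'=m$. ∎

Every subsequential limit $\mu$ therefore equals $m$. This proves Theorem B(b), and with it Theorem A.
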